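\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\O{\mathcal{O}}
\def\F{\mathcal{F}}
\def\g{\mathfrak{g}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}

\title[The Unipotent Orbit of the Theta Representation]{The Unipotent Orbit of the Theta Representation on Higher Covers of Symplectic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $r>1$ odd, the theta representation of the $r$-fold cover of $Sp_{2l}$ is spanned by residues of Eisenstein series. Friedberg and Ginzburg conjectured a formula for the largest unipotent orbit that supports its Fourier coefficients, and proved it when $l$ lies in one of six residue classes modulo $r$. We prove the conjecture for all $r$ and $l$, together with its analogue for the $2r$-fold cover. In particular, the theta representation of the $r$-fold cover is globally generic when $2l<r$. We also find the orbit of each nonarchimedean local component, including those at the places dividing $r$. The main step identifies a descent from the $2r$-fold cover with the theta representation of the $r$-fold cover. It rests on excluding cuspidal constituents by the positivity of residues of intertwining operators.
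\end{abstract}

\maketitle

\section{Introduction}\label{intro}

On the double cover of a symplectic group, theta functions are explicit sums and their Fourier coefficients can be read off. On covers of higher degree they are known only as residues of Eisenstein series, and it is already a problem to decide which coefficients vanish. The coefficients are indexed by unipotent orbits, and one asks for the largest orbit that supports a nonzero one. For covers of general linear groups this was answered by Kazhdan and Patterson \cite{K-P} for Whittaker coefficients and by Cai \cite{C} in general. There the mirabolic subgroup allows one to deduce global genericity from local genericity. No such principle is available for symplectic groups.

Let $r>1$ be odd, and let $\Theta_{2l}^{(r)}$ be the theta representation of the $r$-fold cover of $Sp_{2l}$ over a number field. Friedberg and Ginzburg \cite{F-G3} used it to extend the classical theta lift to higher covers. They conjectured that its orbit is the largest symplectic partition of $2l$ with no part greater than $r$. They proved the vanishing that this predicts, and they proved the nonvanishing for $l\equiv 0,\pm1,\pm2,-3 \pmod r$. This settles $r=3,5$, and leaves the genericity of $\Theta_6^{(7)}$ as the first open case. The genericity of $\Theta_{r-1}^{(r)}$ is a hypothesis in \cite{F-G2}. For all Whittaker characters at once, it is the Orbit Conjecture assumed in \cite{F-G4}.

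More is known locally. Gao \cite{Gao2} computed the Whittaker spaces at places prime to the degree of the cover. Gao and Tsai \cite{G-T} conjectured a formula for the local orbit for general groups, and Karasiewicz, Okada and Wang \cite{K-O-W} proved it for a class of tame covers. As the last authors point out, this bounds the global orbit from above but leaves the global problem open.

In this paper we prove the conjecture of Friedberg and Ginzburg for every $r$ and $l$, and we prove the Orbit Conjecture. We also determine the orbit of the theta representation $\Theta_{2l}^{(2r)}$ of the $2r$-fold cover, and the local orbits at all finite places. These results form Theorem~\ref{main}. One consequence is that every generic cuspidal representation of $Sp_{2n}^{(r)}(\A)$ has a nonzero generic lift to $SO_{2n+r+1}^{(r)}(\A)$. We do not treat covers of degree divisible by four, nor the Descent Conjecture of \cite{F-G4}.

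The central case is the genericity of $\Theta_{r-1}^{(r)}$. In \cite{F-G2} one descends from the $r$-fold cover to the $2r$-fold cover. We go in the other direction. The representation $\Theta_{2r}^{(2r)}$ supports the orbit $(r,r)$, and on the $2r$-fold cover this orbit can be raised to $(r+1,r-1)$. So a Fourier--Jacobi descent of $\Theta_{2r}^{(2r)}$ is a generic representation of $Sp_{r-1}^{(r)}(\A)$, with the same exponents as $\Theta_{r-1}^{(r)}$. To identify the two we must show that no cuspidal representation occurs in the descents of this rank or less. Such a cuspidal representation would force an intertwining operator to have a pole. We show that the residue would be indefinite, contrary to the Maass--Selberg relation. This argument needs information at every finite place, and so we must also bound the local orbit at the places dividing $2r$.

Several of the tools come from earlier work. The descent and the computation of its constant terms are due to Ginzburg, Rallis and Soudry \cite{G-R-S3}, and were adapted to higher covers in \cite{F-G2}. Constraining a maximal orbit by exponents goes back to M\oe glin \cite{Mo}, and a global instance is \cite{F-G3}, Proposition 6. We carry it out using the deformation of Gomez, Gourevitch and Sahi \cite{G-G-S1}, \cite{G-G-S2}. Extracting local information from the functional equation of an Eisenstein series is an idea of the Langlands--Shahidi method.

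Section~\ref{groups} fixes the notation and recalls the theta representations. Section~\ref{orbit} states the main theorem and proves the vanishing at all finite places (Proposition~\ref{vanish}). Section~\ref{descent} describes the descent and its constant terms. Section~\ref{cusp} concerns cuspidal theta representations, which are excluded in Theorem~\ref{nocusp}. In Section~\ref{nonvan} we identify the descent (Theorem~\ref{identity}) and complete the proof.

\section{Groups and Covering Groups}\label{groups}

Throughout, $r>1$ is odd, $r_1=(r-1)/2$, and $F$ is a number field containing $\mu_r$, with adeles $\A$. All archimedean places of $F$ are complex; let $d$ be their number. We write $[U]=U(F)\backslash U(\A)$. Fix a nontrivial character $\psi$ of $F\backslash\A$. For $\beta\in F^\times$ let $\psi_\beta(x)=\psi(\beta x)$, and let $\gamma_\beta$ be the associated Weil factor. A product or quotient of two Weil factors is a character of $F^\times\backslash\A^\times$ of order at most two.

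For $\kappa\in\{1,2\}$, let $Sp_{2l}^{(\kappa r)}$ be the local or adelic cover of \cite{F-G3}, Section 2. The $2r$-fold cover is the fibre product of the $r$-fold and double covers. Rational points and unipotent subgroups are lifted canonically, and all representations are genuine. We pass between smooth and $K$-finite vectors without comment. A representation is \emph{generic} if it has a nonzero Whittaker coefficient (locally, a nonzero Whittaker functional) for some nondegenerate character.

The roots of $Sp_{2l}$ are $\pm\varepsilon_i\pm\varepsilon_j$ and $\pm2\varepsilon_i$. Let $P_a$ be the standard parabolic subgroup with Levi factor $GL_a\times Sp_{2l-2a}$, and $N_a$ its unipotent radical. The inverse images of the two factors commute. Locally, $c_a$ denotes the normalized Jacquet functor for $P_a$. Globally it denotes the normalized constant term, restricted to the Levi factor. The inverse image $GL_a^{(r)}$ of $GL_a$ in the $r$-fold cover is a cover of Kazhdan--Patterson type, with twisting parameter $r_1$. To pass to the inverse image in the $2r$-fold cover, one multiplies representations by a Weil factor. Characters of $GL_1$ are viewed on $GL_a$ through the determinant, and we put
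$$\nu=|\cdot|^{1/r}.$$

For $t\in GL_1$, let $z(t)$ be the $r$-th power of any lift of $t$ to $GL_1^{(r)}$. Then $z$ is a homomorphism, and its image together with $\mu_r$ generates the center. Let $\Delta_1$ be the irreducible representation of $GL_1^{(r)}$ on which all $z(t)$ act trivially. Globally, it is the space of all automorphic forms with this property. We write $I(\chi_1,\dots,\chi_l)$ for the principal series induced from $\chi_1\Delta_1\otimes\dots\otimes\chi_l\Delta_1$, and we refer to this inducing representation as the exponent $(\chi_1,\dots,\chi_l)$.

Let $v$ be any finite place and $\chi$ a nonunitary character of $F_v^\times$. The representation $I(\chi)$ of $SL_2^{(r)}(F_v)$ is reducible exactly when $\chi^r=|\cdot|^{\pm1}$. The representation $I(\gamma_1\chi)$ of $SL_2^{(2r)}(F_v)$ is reducible exactly when $\chi^{2r}=|\cdot|^{\pm1}$. See Szpruch \cite{Sz}, where the residual characteristic is arbitrary.

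We recall the theta representations from \cite{K-P}, Theorems I.2.9 and II.2.1, \cite{F-G2}, Section 2, and \cite{F-G3}, Proposition 1. Put $\lambda_1=1$ and $\lambda_2=\gamma_1\nu^{1/2}$. The space $\Theta_{2l}^{(\kappa r)}$ of multi-residues of the Borel Eisenstein series is irreducible and orthogonal to the cusp forms. The Borel constant term maps it isomorphically onto
$$\otimes_v\Theta_{2l,v}^{(\kappa r)}\subset I(\lambda_\kappa\nu^{-l},\dots,\lambda_\kappa\nu^{-1}),$$
where each local factor is the unique irreducible subrepresentation. At a finite place it is the only nonzero subrepresentation whose Jacquet module has a single exponent. In the same way one has the theta representation $\Delta_a$ of $GL_a^{(r)}$, with exponent $(\nu^{-(a-1)/2},\dots,\nu^{(a-1)/2})$. Globally and at each finite place,
\begin{equation}\label{const}
c_a\Theta_{2l}^{(\kappa r)}=\lambda_\kappa\nu^{-l+(a-1)/2}\Delta_a\otimes\Theta_{2l-2a}^{(\kappa r)},\qquad 1\le a\le l.
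\end{equation}
Here $\Theta_0^{(\kappa r)}=\C$, which we count as generic.

The first lemma is essentially due to Kazhdan and Patterson; see also \cite{F-K-S}. We give the argument because we need it at the places dividing $r$.

\begin{lemma}\label{GL}
The representation $\Delta_a$ is generic if and only if $a\le r$. The same holds for $\Delta_{a,v}$ at every finite place $v$.
\end{lemma}

\begin{proof}
At places prime to $r$ this is \cite{K-P}, Theorem I.3.5. Global genericity implies genericity at every place. So it suffices to show that $\Delta_a$ is generic if $\Delta_{a,v}$ is generic for one finite $v$.

Let $V_0\ne0$ be the bottom term of the Bernstein--Zelevinsky filtration of $\Delta_{a,v}$ under the mirabolic subgroup. Let $V\subset\Delta_a$ be the tensor product of $V_0$ with the other local components. Expand $\varphi\in V$ along the columns of the mirabolic subgroup, one at a time. At each stage the trivial character gives a functional that vanishes on $V_0$. Hence $\varphi(e)$ is a sum of values of the Whittaker coefficient of $\varphi$. If $\Delta_a$ is not generic, then $\varphi(e)=0$ for all $\varphi\in V$. But $V$ is stable under the adelic points away from $v$, and $GL_a(F)$ is dense in $GL_a(F_v)$. This forces $V=0$, a contradiction.
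\end{proof}

\begin{lemma}\label{down}
If $\Theta_{2l}^{(\kappa r)}$ is generic, then so is $\Theta_{2l-2}^{(\kappa r)}$.
\end{lemma}

\begin{proof}
By \cite{F-G2}, Section 2, $\Theta_{2l}^{(\kappa r)}$ consists of residues of Eisenstein series induced from $\lambda_\kappa\nu^s\Delta_1\otimes\Theta_{2l-2}^{(\kappa r)}$. Unfold a Whittaker coefficient of this series for $\mathrm{Re}(s)$ large. Only the open Bruhat cell contributes, and it has a Whittaker coefficient of $\Theta_{2l-2}^{(\kappa r)}$ as an inner integral. If all of these vanish, so do the Whittaker coefficients of the series and of its residues.
\end{proof}

\section{The Unipotent Orbit of the Theta Representation}\label{orbit}

Let $X$ be a nilpotent element of $\g=\mathfrak{sp}_{2l}$, and let $H_0$ be the semisimple element of an $\mathfrak{sl}_2$-triple with $[H_0,X]=-2X$. The eigenspaces of $H_0$ with eigenvalue at least $2$ define a unipotent group, with the character $u\mapsto\psi(\tr(X\log u))$. A representation $\pi$ \emph{supports} a partition if, for some $X$ of that Jordan type, the corresponding Fourier coefficient (locally, twisted Jacquet module) is nonzero. Let $\O(\pi)$ be the set of maximal partitions that $\pi$ supports.

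Write $l=Nr+l_0$ with $0\le l_0<r$, and set
$$\O_{2l}^{(r)}=\begin{cases}(r^{2N},2l_0)&\text{if }2l_0<r,\\ (r^{2N},r-1,2l_0-r+1)&\text{if }2l_0>r,\end{cases}
\qquad
\O_{2l}^{(2r)}=\begin{cases}(2l)&\text{if }2l\le r+1,\\ (r+1)\cup\O_{2l-r-1}^{(r)}&\text{if }2l>r+1.\end{cases}$$
Thus $\O_{2l}^{(\kappa r)}$ is the largest symplectic partition of $2l$ whose elements $X$ satisfy $\rank X^r\le\kappa-1$.

\begin{conjecture}[Friedberg and Ginzburg \cite{F-G2}, \cite{F-G3}]\label{conj}
$\O(\Theta_{2l}^{(r)})=\{\O_{2l}^{(r)}\}$.
\end{conjecture}

Our main result is the following.

\begin{theorem}\label{main}
Let $r>1$ be odd, $l\ge1$ and $\kappa\in\{1,2\}$.
\begin{enumerate}
\item $\O(\Theta_{2l}^{(\kappa r)})=\{\O_{2l}^{(\kappa r)}\}$. In particular, Conjecture~\ref{conj} holds.
\item $\O(\Theta_{2l,v}^{(\kappa r)})=\{\O_{2l}^{(\kappa r)}\}$ at every finite place $v$.
\item If $2l<r$, then $\Theta_{2l}^{(r)}$ has a nonzero Whittaker coefficient for every nondegenerate character.
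\end{enumerate}
\end{theorem}

Part (3) with $2l=r-1$ is the Orbit Conjecture of \cite{F-G4}. So Proposition 3(2) of that paper becomes unconditional.

\begin{corollary}
Let $\pi$ be an irreducible genuine cuspidal representation of $Sp_{2n}^{(r)}(\A)$. Its lift to $SO_{2n+r+1}^{(r)}(\A)$, as defined in \cite{F-G3}, is generic if and only if $\pi$ is generic. In particular, the lift of a generic $\pi$ is nonzero.
\end{corollary}

In the rest of this section we prove the vanishing, working over $F_v$ with $v$ finite. Let $H$ be a semisimple element with rational eigenvalues such that $[H,X]=-2X$. Let $U_H$ be the unipotent group defined by the eigenvalues $\ge1$, and let $\sigma$ be its irreducible representation attached by the orbit method to $\psi(\tr(X\,\cdot))$. Put $\pi_{H,X}=(\pi\otimes\sigma^\vee)_{U_H}$. Let $\mathcal N(\pi)$ be the set of $X$ such that $\pi_{H,X}\neq0$ for some $H$ coming from a cocharacter. The space $\pi_{H_0,X}$ is nonzero exactly when the twisted Jacquet module above is nonzero. We use two results of M\oe glin and Waldspurger \cite{M-W1}, for $\pi$ irreducible and admissible.
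\begin{enumerate}
\item[(W1)] If the orbit of $X$ is maximal in $\mathcal N(\pi)$, then $\pi_{H,X}$ is nonzero and finite dimensional for every $H$ coming from a cocharacter.
\item[(W2)] If $\pi$ is a subrepresentation of the representation induced from an irreducible representation $\tau$ of the Levi factor of $P$, then every element of $\mathcal N(\pi)$ is conjugate to an element of $\overline{\mathcal N(\tau)}+\mathfrak n_P$.
\end{enumerate}
Statement (W1) is \cite{M-W1}, I.16 and I.17. It was proved for covers, in every residual characteristic, by Patel \cite{P}. Statement (W2) is \cite{M-W1}, II.1.3. It is deduced from the local character expansion and the formula for an induced character, so by \cite{Li} and \cite{P} it holds for covers.

\begin{proposition}\label{vanish}
Let $v$ be any finite place. Every $X\in\mathcal N(\Theta_{2l,v}^{(\kappa r)})$ satisfies $\rank X^r\le\kappa-1$. Hence every partition supported by $\Theta_{2l,v}^{(\kappa r)}$ or by $\Theta_{2l}^{(\kappa r)}$ is at most $\O_{2l}^{(\kappa r)}$.
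\end{proposition}

\begin{proof}
Let $X_0\in\mathcal N(\Theta_{2l,v}^{(\kappa r)})$. Put $L=l+Nr$ with $N$ large, and $\pi=\Theta_{2L,v}^{(\kappa r)}$. By \eqref{const} and Lemma~\ref{GL}, $\mathcal N(\pi)$ contains the sum of $X_0$ and $N$ regular nilpotent elements of $\mathfrak{gl}_r$. Choose $X$ in a maximal orbit of $\mathcal N(\pi)$ whose closure contains this sum. Then $\rank X^r\ge\rank X_0^r$, and the partition of $X$ has at most $2l+2N$ parts.

We first show that $r$ is one of the parts. By (W1) and Lemma~\ref{GL}, all parts of a maximal orbit of $\Delta_{L,v}$ are at most $r$. Indeed, such an orbit is regular in a Levi subgroup, and the corresponding Jacquet module must be generic. So (W2), applied to $P_L$, gives $X^{2r}=0$.

Let $q$ be a part of $X$. Suppose that $q$ is odd, or that it occurs at least five times. Then its multiplicity space contains a hyperbolic plane. So we may assume that $X$ lies in the Levi factor of $P_q$ and is regular in $\mathfrak{gl}_q$. Let $Z$ be the central cocharacter of $GL_q$. Applying (W1) to $H_0+tZ$ with $t$ large shows that $\Delta_{q,v}$ is generic, so $q\le r$. Thus the parts greater than $r$ are even, are at most $2r$, and occur at most four times each. Their sum is at most $4r(r+1)$. If $r$ were not a part, we would have
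$$2l+2Nr\le(r-1)(2l+2N)+4r(r+1),$$
which is false for $N$ large.

Now take $q=r$ above. Then $X$ has type $(r^2)\cup\O'$, and $Z$ is the coroot of a copy of $SL_2$ that centralizes $X$ and $H_0$. Put $\pi_t=\pi_{H_0+tZ,X}$. By (W1), $\pi_0$ is a finite dimensional smooth representation of a finite cover of $SL_2(F_v)$. So this group acts through a finite quotient, and the eigenvalues of $Z(x)$ on $\pi_0$ have absolute value one.

We follow these absolute values as $t$ increases. Let $\g(i,k)$ be the space on which $H_0$ acts by $i$ and $Z$ by $k$, and let $\g^X$ be the centralizer of $X$. As $t$ crosses $t_0>0$, the spaces $\g(i,k)$ with $i+t_0k=1$ enter the unipotent group if $k>0$, and leave it if $k<0$. The form $\tr(X[\cdot,\cdot])$ pairs the leaving spaces perfectly with the entering spaces modulo $\g^X$. Take coinvariants under the entering part of $\g^X$, and then exchange roots (\cite{G-R-S1}, Lemma 2.2). This gives a surjection $\pi_{t_0-\epsilon}\to\pi_{t_0+\epsilon}$. It multiplies the action of $Z(x)$ by $|x|^k$ for each dimension of each entering space $\g(i,k)$ modulo $\g^X$. Passing from $\pi_0$ to $\pi_\epsilon$ amounts to choosing a polarization. This contributes $|x|^{k/2}$ for each dimension of $\g(1,k)$, $k>0$.

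Let $\g_k$ be the space on which $Z$ acts by $k>0$. By the preceding count, an irreducible $\mathfrak{sl}_2$-submodule of $\g_k$ of dimension $n$ contributes $|x|^{k(n-1)/2}$ in total, whatever the parity of $n$. Also, $\delta_{P_r}^{1/2}(Z(x))$ is the product of the factors $|x|^{kn/2}$. For large $t$, the space $\pi_t$ is a quotient of $\delta_{P_r}^{1/2}c_r\pi$, and it is nonzero by (W1). Therefore the central exponent of $c_r\pi$ has absolute value $|x|^{-e}$, where
$$2e=\dim(\g_1\cap\g^X)+2\dim(\g_2\cap\g^X)=\sum_{q\in\O'}\min(q,r)+r+1.$$
Here we used that $\g_1$ is the tensor product of the $\mathfrak{sl}_2$-modules of types $(r)$ and $\O'$, and that $\g_2$ is the symmetric square of the first. On the other hand, \eqref{const} gives $2e=2L-r+1-(\kappa-1)$. Since the parts of $\O'$ add up to $2L-2r$, we conclude that
$$\rank X^r=\sum_{q\in\O'}\bigl(q-\min(q,r)\bigr)=\kappa-1.$$
This proves the local statement. The global one follows, since a nonzero Fourier coefficient gives a nonzero local functional.
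\end{proof}

\section{Description of the Descent}\label{descent}

Let $k\ge1$, $m\ge0$ and $\beta\in F^\times$. Let $U_k\subset Sp_{2k+2m}$ be the unipotent radical of the standard parabolic subgroup with Levi factor $GL_1^k\times Sp_{2m}$. Put $\psi_k(u)=\psi(u_{1,2}+\dots+u_{k-1,k})$, and let $\ell$ be the projection of $U_k$ onto the Heisenberg group in $2m+1$ variables. Let $\omega$ be the Weil representation for $\psi_\beta$, with theta series $\theta^\Phi$.

Let $\pi$ be an automorphic space on $Sp_{2k+2m}^{(\kappa r)}(\A)$. By this we mean a right-invariant space of smooth genuine functions of uniform moderate growth that are left invariant under the rational points. The descent $D_{k,\beta}(\pi)$ is the span of the functions
\begin{equation}\label{FJ}
g\mapsto\int\limits_{[U_k]}\varphi(ug)\,\overline{\theta^\Phi(\ell(u)g)}\,\psi_k^{-1}(u)\,du,\qquad\varphi\in\pi.
\end{equation}
It is an automorphic space on $Sp_{2m}^{((3-\kappa)r)}(\A)$. For $m=0$ the integral is a Whittaker coefficient. At a finite place we put $D_{k,\beta}(\pi)=(\pi\otimes\omega^\vee\otimes\psi_k^{-1})_{U_k}$. The integral \eqref{FJ} factors through this module. In both settings the descent is zero unless $\pi$ supports $(2k,1^{2m})$.

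\begin{definition}
A sequence $(\pi_{2l})_{l\ge0}$ of automorphic spaces, or of smooth representations at a finite place, is a tower with character $\lambda$ if
$$c_a\pi_{2l}=\lambda\nu^{-l+(a-1)/2}\Delta_a\otimes\pi_{2l-2a},\qquad 1\le a\le l.$$
\end{definition}

Locally, such an equality denotes an isomorphism. Globally, it means that the two spaces of functions have the same closure for uniform convergence on compact sets. Spaces with the same closure have the same nonzero Fourier coefficients. By \eqref{const}, the theta representations form a tower with character $\lambda_\kappa$. The next result is a form of the tower property of \cite{G-R-S3}, Chapter 7; compare \cite{F-G2}, Section 4.

\begin{proposition}\label{tower}
Let $(\pi_{2l})$ be a local or global tower with character $\lambda$, and let $1\le a\le m$. Suppose that $D_{k+i,\beta}(\pi_{2(k+i+m-a)})=0$ for $1\le i\le a$. Then
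$$c_aD_{k,\beta}(\pi_{2k+2m})=\lambda'\nu^{-m+(a-1)/2}\Delta_a\otimes D_{k,\beta}(\pi_{2k+2m-2a}),\qquad\lambda'=\lambda\gamma_\beta^{-1}\nu^{r/2-k}.$$
\end{proposition}

\begin{proof}
We give the global argument first. Let $Y=\{k+1,\dots,k+a\}$, and let $y,y'$ range over $Y$. Let $N_Y$ be the conjugate of $N_a\subset Sp_{2k+2m}$ with roots $\varepsilon_y+\varepsilon_{y'}$ and $\varepsilon_y\pm\varepsilon_j$, $j\notin Y$. Let $U'$ be the group $U_k$ for the copy of $Sp_{2k+2m-2a}$ on the indices outside $Y$, and let $\omega'$ be the corresponding Weil representation.

For $1\le i\le k$, let $A_i$ be the abelian group with roots $\varepsilon_i-\varepsilon_y$, and $B_i$ the one with roots $\varepsilon_y-\varepsilon_i$. Let $C$ be generated by $U'$ and the root subgroups of $N_Y$ that lie in no $B_i$. Put
$$R_i=C\,A_1\cdots A_i\,B_{i+2}\cdots B_k,\qquad 0\le i\le k-1.$$
These are unipotent groups normalized by $M=GL_a\times Sp_{2m-2a}$, and $R_0B_1=N_YU'$. Let $R$ be one of the $R_i$, or $N_YU'$. The maps $\psi_k$ and $\ell$ extend from $U'$ to $R$, trivially on the other root subgroups. Let $\F(R)$ be the space of functions on the cover of $M$ given by \eqref{FJ} with $R$ and $\omega'$ in place of $U_k$ and $\omega$.

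The constant term of \eqref{FJ} along $N_a\subset Sp_{2m}$ is an integral over $[R_{k-1}A_k]$. Take $\Phi=\Phi_1\otimes\Phi_2$, where $\Phi_1$ is a Schwartz function on $A_k(\A)$ and $\Phi_2\in\omega'$. Then $\theta^\Phi$ is a sum over $A_k(F)$, and we collapse this sum with the integral over $[A_k]$. We obtain an integral over $x\in A_k(\A)$ of $\overline{\Phi_1(x)}$ times the $R_{k-1}$-coefficient of the right translate of $\varphi$ by $x$. For $g\in GL_a$, the Weil representation contributes $\gamma_\beta^{-1}|\det g|^{1/2}$, and moving $g$ past $x$ contributes $|\det g|^{-1}$. Since $\Phi_1$ is arbitrary, the unnormalized constant terms form the space $\gamma_\beta^{-1}|\det|^{-1/2}\F(R_{k-1})$.

For $1\le i\le k-1$, the commutator of $A_i$ and $B_{i+1}$ lies in the root subgroup of $\varepsilon_i-\varepsilon_{i+1}$, so $\psi_k$ puts these two groups in duality. By root exchange (\cite{G-R-S3}, Lemma 7.1), the $R_i$-coefficient is the integral over $A_i(\A)$ of right translates of the $R_{i-1}$-coefficient. The same holds in the other direction with $B_{i+1}$. These integrals converge uniformly on compact sets. Taking the Jacobian into account, we get $\F(R_i)=|\det|^{-1}\F(R_{i-1})$.

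Finally, expand the $R_0$-coefficient along $[B_1]$. The trivial character gives $\F(N_YU')$. By the definition of a tower, this is
$$\delta_{P_a}^{1/2}\,\lambda\nu^{-k-m+(a-1)/2}\Delta_a\otimes D_{k,\beta}(\pi_{2k+2m-2a}),$$
with $P_a$ taken in $Sp_{2k+2m}$. Under $GL_a(F)$, each nontrivial character is conjugate to the one given by $\psi$ on the root $\varepsilon_{k+a}-\varepsilon_1$. Move the index $k+a$ in front of $1,\dots,k$. The coefficient for this character then becomes the $R_0$-coefficient with $(k+1,a-1)$ in place of $(k,a)$. Repeating the expansion, we express it in terms of the descents $D_{k+i,\beta}(\pi_{2(k+i+m-a)})$, $1\le i\le a$. These vanish by hypothesis, so $\F(R_0)=\F(N_YU')$.

The unnormalized constant term is therefore $\gamma_\beta^{-1}|\det|^{1/2-k}\F(N_YU')$. The characters $\delta_{P_a}^{1/2}$ for $Sp_{2k+2m}$ and $Sp_{2m}$ differ by $|\det|^k$, and $|\det|^{1/2}=\nu^{r/2}$. The formula follows.

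Locally, let $\F(R)$ be the corresponding space of coinvariants. The first step holds because the restriction of $\omega$ to $R_{k-1}A_k$ is compactly induced from $\omega'$. The second is local root exchange (\cite{G-R-S1}, Lemma 2.2). In the third, the Fourier expansion is replaced by the exact sequence for the two orbits of $GL_a$ on the characters of $B_1$ (\cite{B-Z}, Section 3). The Jacobians are the same.
\end{proof}

\section{Cuspidal Theta Representations}\label{cusp}

A cuspidal representation may agree with a theta representation at almost all places. For general linear groups this is studied in \cite{F-G1}. We now exclude it in the case that we need.

\begin{theorem}\label{nocusp}
Let $1\le j\le r_1$. There is no irreducible genuine cuspidal representation $\rho$ of $Sp_{2j}^{(r)}(\A)$ with the following two properties.
\begin{enumerate}
\item[(a)] $\rho_v\cong\Theta_{2j,v}^{(r)}$ for almost all $v$.
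\item[(b)] At every finite place $v$, each eigenvalue of $z(t)$ on $c_1\rho_v$ has absolute value $|t|^{-j}$.
\end{enumerate}
\end{theorem}

Suppose that $\rho$ exists. Let $J(s)$ be the representation of $Sp_{2j+2}^{(r)}(\A)$ induced from $\nu^s\Delta_1\otimes\rho$, realized in the compact picture. Let $M(s):J(s)\to J(-s)$ be the standard intertwining operator. The theory of Eisenstein series with cuspidal data on covers (\cite{M-W2}, Chapter IV) gives the following facts.
\begin{enumerate}
\item[(E1)] $M(-s)M(s)=1$, and $M(s)$ is self-adjoint for real $s$.
\item[(E2)] A pole of $M(s)$ at a point $s>0$ is simple, and the residue is positive semidefinite.
\end{enumerate}
The positivity comes from the Maass--Selberg relation: the residue computes the norm of the residual Eisenstein series.

Let $S$ be a finite set of places that contains the archimedean ones, and outside which all data are unramified and (a) holds. On vectors unramified outside $S$, the Gindikin--Karpelevich formula (see \cite{Gao1}) gives
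\begin{equation}\label{GK}
M(s)=g^S(s)\bigotimes_{v\in S}M_v(s),\qquad g^S(s)=\prod_{i=-j}^j\frac{\zeta^S(s+i)}{\zeta^S(s+i+1)}=\frac{\zeta^S(s-j)}{\zeta^S(s+j+1)}.
\end{equation}
Here $\zeta^S$ is the partial Dedekind zeta function. For finite $v$, the operator $M_v(s)$ is rational in $q_v^{-s/r}$ (see \cite{Li}).

\begin{lemma}\label{finite}
For every finite $v$, the operator $M_v(s)$ has no real pole other than possibly $s=0$ and $s=j$.
\end{lemma}

\begin{proof}
Let $s_0$ be a real pole. The leading Laurent coefficient, evaluated at the identity, is a nonzero map from $c_1J_v(s_0)$ to $\nu^{-s_0}\Delta_1\otimes\rho_v$. It vanishes on the functions supported in the open double coset of $P_1$, since for these the defining integral is entire.

By the Geometrical Lemma \cite{B-Z}, the rest of $c_1J_v(s_0)$ has two pieces. On the piece from the closed double coset, $z(t)$ acts by $|t|^{s_0}$. On the piece from the middle double coset it acts as on $c_1\rho_v$, so with absolute value $|t|^{-j}$ by (b). Hence $-s_0=s_0$ or $-s_0=-j$.
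\end{proof}

\begin{lemma}\label{infinite}
The operator $\bigotimes_{v\mid\infty}M_v(s)$ has a pole of order at most $d$ at $s=-j$.
\end{lemma}

\begin{proof}
At a complex place the cover splits, and $\rho_v$ embeds in a principal series with characters $\chi_1,\dots,\chi_j$. Then $M_v(s)$ is the restriction of a product of $2j+1$ operators for $SL_2(\C)$. These are attached to the characters $\nu^s\chi$ with $\chi\in\{1,\chi_1^{\pm1},\dots,\chi_j^{\pm1}\}$. Write $\chi(x)=x^{a/r}\bar x^{b/r}$, where $a-b\in r\Z$. The operator for $\nu^s\chi$ has only simple poles, and they lie where $s+\max(a,b)\in r\Z_{\le0}$. Its composite with the reverse operator is a nonzero constant times $(s+a)^{-1}(s+b)^{-1}$. See for example \cite{D}.

By the functional equation, $\zeta_F(1-x)/\zeta_F(x)$ is an exponential function of $x$ times $(\Gamma(x)/\Gamma(1-x))^d$. Apply this with $x=j+1\pm s$. We find that $g^S(s)g^S(-s)$ is $\prod_{i=-j}^j(s+i)^{2d}$ times a product of rational functions of the $q_v^{-s}$, for $v\in S$ finite. By (E1) and \eqref{GK}, each $M_v(-s)M_v(s)$ is a scalar, and the function
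$$Q(s)=\prod_{i=-j}^j(s+i)^{2d}\Big/\prod_{v\mid\infty}\prod_\chi(s+a)(s+b)$$
is a finite product of rational functions of the $q_v^{-s/r}$. Choose real numbers $t_n\to\infty$ such that $q_v^{\sqrt{-1}\,t_n/r}\to1$ for all finite $v\in S$. For generic $s$ we get
$$Q(s)=\lim_{n\to\infty}Q(s+\sqrt{-1}\,t_n)=1.$$

It follows that all the numbers $a$ and $b$ are integers in $[-j,j]$, and that each such integer occurs $2d$ times among them. Since $2j<r$ and $a-b\in r\Z$, we have $a=b$ in every pair. So exactly $d$ pairs have $a=j$. Using $2j<r$ once more, we see that only these pairs can give a pole at $s=-j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nocusp}]
Since $F$ is totally complex, $\zeta^S$ has a zero of order $d$ at $-2j$. It has a simple pole at $1$. So $g^S(s)$ has a zero of order $d+1$ at $s=-j$. By Lemmas~\ref{finite} and \ref{infinite}, $M(s)$ vanishes at $s=-j$ on the vectors unramified outside $S$. By (E1), it has a pole on these vectors at $s=j$.

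Fix $v\notin S$. Let $A(s)=g_v(s)^{-1}M_v(s)$, where
$$g_v(s)=\frac{1-q_v^{-s-j-1}}{1-q_v^{-s+j}}.$$
Thus $A(s)$ fixes the spherical vector. We have $M(s)=A(s)\otimes M'(s)$, where $M'(s)$ is the restriction of $M(s)$ to the vectors spherical at $v$. By (E1), $A(s)$ is self-adjoint for real $s$, and $A(-s)A(s)=1$. The operator $M'(s)$ has a pole at $s=j$, with nonzero positive semidefinite residue. Hence (E2) implies that $A(s)$ is holomorphic at $s=j$ and that
\begin{equation}\label{positive}
A(j)\ \text{is positive semidefinite.}
\end{equation}

By Lemma~\ref{finite}, $A(s)$ is holomorphic at each nonzero point of $[-j,j)$. It is also holomorphic at $0$. Otherwise its leading coefficient there would be a nonzero self-adjoint operator of square zero. Since $A(-s)A(s)=1$, the operator $A(s)$ is invertible throughout $[0,j]$.

Now $A(0)$ is a self-adjoint involution. It is not the identity, because there is a function $f$ supported in the open double coset with $(M_v(0)f)(e)\ne0=f(e)$. So $A(0)$ has the eigenvalue $-1$ on the finite dimensional space of vectors fixed by some open normal subgroup of the maximal compact subgroup. On this space $A(s)$ is a continuous family of invertible self-adjoint operators for $0\le s\le j$. Hence $A(j)$ has a negative eigenvalue. This contradicts \eqref{positive}.
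\end{proof}

\section{Nonvanishing of the Fourier Coefficients}\label{nonvan}

We use three results about an automorphic space $\pi$.
\begin{enumerate}
\item[(G1)] Suppose that $c_a\pi$ has a nonzero coefficient that is a Whittaker coefficient on $GL_a$ and is attached to $\O$ on the symplectic factor. Then $\pi$ supports $(a^2)\cup\O$. This is a case of \cite{G-G-S1}, Theorem C; see also \cite{G-G-S2}.
\item[(G2)] Suppose that all parts of $\O$ are at most $2k$. Then $\pi$ supports $(2k)\cup\O$ if and only if $D_{k,\beta}(\pi)$ supports $\O$ for some $\beta$. See \cite{G-R-S2}, Lemma 2.6, and \cite{J-L}, Section 3.
\item[(G3)] Suppose that $\pi$ supports $(q^2)\cup\O$ with $q$ odd. Suppose also that the associated Fourier--Jacobi coefficient is generic on the copy of $SL_2$ in the stabilizer that corresponds to $(q^2)$. Then $\pi$ supports $(q+1,q-1)\cup\O$. This is \cite{J-L-S}, Proposition 6.5.
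\end{enumerate}
The last result is stated for arbitrary finite covers. The first two are proved by Fourier expansions and root exchanges on unipotent subgroups, and so they hold on covers, as in \cite{F-G3}, Section 4.

Note also that a nonzero genuine automorphic space on a nontrivial cover of $SL_2(\A)$ is generic. Otherwise its elements would be left invariant under the upper and lower unipotent subgroups, which generate the cover.

\begin{lemma}\label{raise}
Let $0\le m\le r_1$, and suppose that $\Theta_{2m}^{(2r)}$ is generic. Then $\Theta_{2r+2m}^{(2r)}$ supports $(r+1,r-1,2m)$.
\end{lemma}

\begin{proof}
By \eqref{const}, Lemma~\ref{GL} and (G1), it supports $(r,r,2m)$. The copy of $SL_2$ in the stabilizer is embedded diagonally in $r$ long root copies. Over it the $r$-fold cover splits, while the double cover does not, since $r$ is odd. The weight one space of the orbit is a sum of $2m$ copies of the standard representation of $SL_2$. As $2m$ is even, the associated Weil representation does not change the cover. So the Fourier--Jacobi coefficient is genuine on the double cover of $SL_2(\A)$, and hence it is generic. Now apply (G3).
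\end{proof}

\begin{theorem}\label{identity}
There is a $\beta\in F^\times$ such that
$$D_{r_1+1,\beta}\bigl(\Theta_{r+1+2m}^{(2r)}\bigr)=\Theta_{2m}^{(r)},\qquad 0\le m\le r_1.$$
Moreover, $\Theta_{r-1}^{(r)}$ and $\Theta_{r+1}^{(2r)}$ are generic.
\end{theorem}

\begin{proof}
Write $D_m$ for the left side, and $D_{m,v}$ for its local analogue. By Lemma~\ref{raise} with $m=0$ and (G2), we may choose $\beta$ so that $D_{r_1}$ is generic. By Proposition~\ref{vanish}, all descents $D_{k,\beta}$ with $k>r_1+1$ vanish on the theta representations of the $2r$-fold cover, globally and at every finite place. So by Proposition~\ref{tower}, $(D_m)$ and $(D_{m,v})$ are towers with character $\eta=\gamma_1\gamma_\beta^{-1}$, where $\eta^2=1$.

We record a local observation. Let $v$ be finite and $m\ge1$. Let $E$ be a nonzero subrepresentation of $I_v(\eta\nu^{-m},\dots,\eta\nu^{-1})$ whose Jacquet module has only this exponent. Then
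\begin{equation}\label{obs}
\eta_v=1\quad\text{and}\quad E=\Theta_{2m,v}^{(r)}.
\end{equation}
Indeed, if $\eta_v\neq1$, then $\eta_v^r\ne1$ and $I_v(\eta\nu^{-1})$ is irreducible. The exponent with last entry inverted would then also occur in $E$. The second assertion follows from Section~\ref{groups}.

We claim that $D_m$ is orthogonal to the cusp forms for $1\le m\le r_1$. If not, it has a nonzero projection to an irreducible cuspidal representation $\rho$. Then $\rho_v$ is a quotient of $D_{m,v}$ for every finite $v$. Since Jacquet functors are exact, $\rho$ has property (b) of Theorem~\ref{nocusp}. For almost all $v$, the representation $\rho_v$ is unramified, so its Jacquet module along the Borel subgroup is nonzero. Then $\rho_v$ embeds in $I_v(\eta\nu^{-m},\dots,\eta\nu^{-1})$, and \eqref{obs} gives property (a). This contradicts Theorem~\ref{nocusp}, and proves the claim.

Let $m_0\le r_1$ be the least index with $D_{m_0}\ne0$. If $m_0\ge1$, then $D_{m_0}$ consists of cuspidal functions of uniform moderate growth. These are rapidly decreasing (\cite{M-W2}, Section I.2), and this contradicts the claim. Hence $D_0\ne0$. That is, $\Theta_{r+1}^{(2r)}$ is generic.

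Let $1\le m\le r_1$. Since $D_0\neq0$, the Borel constant term is a nonzero map from $D_m$ to $I(\eta\nu^{-m},\dots,\eta\nu^{-1})$. At each finite place, its image is a sum of quotients of $D_{m,v}$. At each complex place this principal series is irreducible, since the inducing parameter pairs with every coroot to a number of absolute value at most $(2m-1)/r<1$. By \eqref{obs}, $\eta=1$ and the image lies in $\otimes_v\Theta_{2m,v}^{(r)}$. So for each $K$-finite $\varphi\in D_m$ there is a $\theta\in\Theta_{2m}^{(r)}$ with the same Borel constant term.

We show by induction on $m$ that $\varphi=\theta$. Let $1\le a\le m$, and apply $c_a$ to a translate of $\varphi-\theta$ by an element of $K$. By induction, the result lies in the closure of $\nu^{-m+(a-1)/2}\Delta_a\otimes\Theta_{2m-2a}^{(r)}$. It is $K$-finite, so by admissibility it lies in this space itself. On this space the Borel constant term is injective, so the result is zero. Thus $\varphi-\theta$ is cuspidal. It is also orthogonal to the cusp forms, and hence it is zero.

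Since $\Theta_{2m}^{(r)}$ is irreducible, $D_m=\Theta_{2m}^{(r)}$. Taking $m=r_1$, we see that $\Theta_{r-1}^{(r)}$ is generic.
\end{proof}

The range $r<2l<2r$ needs one more lemma, on groups of rank one.

\begin{lemma}\label{SL2}
Let $\eta$ be a character of $F^\times\backslash\A^\times$ with $\eta^2=1$, and let $1<s_0<r$. Let $\varphi$ be a $K$-finite element of an automorphic space on $SL_2^{(r)}(\A)$. If its constant term $f$ lies in $I(\eta\nu^{s_0})$, then $f=0$.
\end{lemma}

\begin{proof}
The intertwining operator on $I(\eta\nu^s)$ is
$$M(s)=\frac{L^S(s,\eta)}{L^S(s+1,\eta)}\bigotimes_{v\in S}M_v(s).$$
So $M(s)$ and the Eisenstein series $E(f,s)$ are holomorphic for $\mathrm{Re}(s)>1$. The function $E(f,s_0)-\varphi$ has constant term $M(s_0)f\in I(\eta\nu^{-s_0})$. The exponent is negative, so this function is square integrable. Subtract its cuspidal projection. What remains is determined by its constant term, and so it lies in the noncuspidal discrete spectrum. That spectrum is spanned by residues at poles with $\mathrm{Re}(s)>0$ (\cite{M-W2}, Chapter VI). There is no pole with $\mathrm{Re}(s)=s_0$, and hence $M(s_0)f=0$.

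Each local representation $I_v(\eta\nu^{s_0})$ is irreducible. This holds at the finite places because $s_0>1$, and at the complex places because $0<s_0/r<1$. So $M(s_0)$ is injective, and $f=0$.
\end{proof}

\begin{proposition}\label{middle}
For $1\le m\le r_1$, the representation $\Theta_{r-1+2m}^{(r)}$ supports $(r-1,2m)$.
\end{proposition}

\begin{proof}
For $m=r_1$ this follows from \eqref{const} with $a=r-1$, Lemma~\ref{GL} and (G1). For the other values, put $\sigma_m=D_{r_1,\beta}(\Theta_{r-1+2m}^{(r)})$. By Theorem~\ref{identity} we may choose $\beta$ so that $\sigma_0\ne0$. By Propositions~\ref{vanish} and \ref{tower}, $(\sigma_m)$ is a tower on the $2r$-fold covers, with character $\gamma_\beta^{-1}\nu^{1/2}$. By (G2), it suffices to show that $\sigma_m$ is generic for $1\le m<r_1$.

The space $\sigma_1$ has a nonzero constant term, so it is nonzero and therefore generic. Let $2\le m<r_1$, and suppose that $\sigma_{m-1}$ is generic but $\sigma_m$ is not. Choose $\beta'$ with $D_{m-1,\beta'}(\sigma_{m-1})\ne0$. Since $D_{m,\beta'}(\sigma_m)=0$, Proposition~\ref{tower} applies to the space $D_{m-1,\beta'}(\sigma_m)$ on $SL_2^{(r)}(\A)$. It shows that the constant terms of this space are not all zero, and that they lie in $I(\eta\nu^{s_0})$ with
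$$\eta=\gamma_\beta^{-1}\gamma_{\beta'}^{-1},\qquad s_0=r_1+1-m.$$
As $2\le s_0<r$, this contradicts Lemma~\ref{SL2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Proposition~\ref{vanish} gives the upper bounds in parts (1) and (2). A partition supported globally is supported at each finite place. So for these two parts it remains to show that $\Theta_{2l}^{(\kappa r)}$ supports $\O_{2l}^{(\kappa r)}$. By \eqref{const}, Lemma~\ref{GL} and (G1), if $\Theta_{2l}^{(\kappa r)}$ supports $\O$, then $\Theta_{2l+2r}^{(\kappa r)}$ supports $(r^2)\cup\O$. Hence we may assume that $2l<2r$ if $\kappa=1$, and that $2l<3r+1$ if $\kappa=2$.

Let $\kappa=1$. For $2l<r$, the representation is generic by Theorem~\ref{identity} and Lemma~\ref{down}. For $r<2l<2r$, apply Proposition~\ref{middle}.

Let $\kappa=2$. For $2l\le r+1$, the representation is generic by Theorem~\ref{identity} and Lemma~\ref{down}. For $2l=r+1+2m$ with $1\le m\le r_1$, its descent is the generic representation $\Theta_{2m}^{(r)}$. So it supports $(r+1,2m)$ by (G2). For $2l=2r+2m$ with $1\le m\le r_1$, apply Lemma~\ref{raise}. This proves parts (1) and (2).

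For part (3), let $b\in F^\times$. Conjugation by $\diag(bI_l,I_l)$ is an automorphism of $Sp_{2l}$ over $F$. Since $Sp_{2l}$ is simply connected, it lifts to $Sp_{2l}^{(r)}(\A)$, compatibly with the rational points \cite{B-D}. It preserves the Borel subgroup and fixes the torus pointwise, so it fixes the $r$-th power of every element of the covering torus. It therefore preserves each space $I(\nu^{s_1},\dots,\nu^{s_l})$, the associated Eisenstein series, and their residues $\Theta_{2l}^{(r)}$. These automorphisms, together with the rational torus, act transitively on the nondegenerate characters. Part (3) now follows from part (1).
\end{proof}

\end{document}
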